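\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\ee}{\mathfrak e}
\newcommand{\nn}{\mathfrak n}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\slow}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\am}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Fast rotating fluids in a closed cylinder]{Vertical boundary layers and the inviscid limit for fast rotating fluids in a closed cylinder}
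\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations in a fast rotating closed cylinder with an arbitrary simply connected analytic section. The no-slip condition holds on the lids and on the vertical wall, and the isotropic viscosity and the Rossby number both equal $\eps$. The fluid is driven from rest by an analytic force, or by an analytic change of the rotation rate, of small amplitude independent of $\eps$. We prove that the velocity converges to a solution of the two-dimensional Euler equations with Ekman friction. We also justify in $L^\infty$, up to the wall and the corners, the expansion formed by the Ekman layers and a nonlinear vertical layer of Prandtl type. This gives in particular a proof of nonlinear spin-up in a container with a side wall.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\mathbb R^2$ be a bounded simply connected domain with analytic boundary. A viscous fluid which fills the cylinder $\Omega=D\times(0,1)$ and rotates fast about the vertical axis obeys
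\begin{equation}\label{NS}\tag{N-S$_\eps$}
\left\{\begin{aligned}
&\dd_tu^\eps-\eps\Delta u^\eps+u^\eps\cdot\nabla u^\eps+\big(\eps^{-1}+a(t)\big)e_3\times u^\eps+\nabla p^\eps=(f,0),\\
&\dive u^\eps=0,\qquad u^\eps|_{\dd\Omega}=0 .
\end{aligned}\right.
\end{equation}
Here $(x,z)\in D\times(0,1)$, $f=f(t,x)$ is a horizontal force, and $a(t)$ is a variation of the rotation rate. The Rossby number is $\eps$ and the Ekman number is $E=\eps^2$. In this scaling the inertia and the friction on the lids are of the same order.

Without a vertical wall the limit $\eps\to0$ is well understood. Grenier and Masmoudi \cite{GM} proved the convergence to the damped Euler equations for well prepared flows of small amplitude, and Masmoudi \cite{M} treated ill prepared data. Rousset \cite{R} replaced smallness by a stability condition on the Ekman layer. In a cylinder, Bresch, Desjardins and G\'erard-Varet \cite{BDG} keep the horizontal viscosity fixed, so that the limit flow satisfies the no-slip condition on the wall. Chemin, Fanelli and Gallagher \cite{CFG} allow an isotropic vanishing viscosity and a shore. Their domain has no vertical wall and their limit equation is linear.

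On a wall parallel to the axis, the linear theory of Stewartson \cite{St} and of Greenspan and Howard \cite{GH} predicts two nested layers, of widths $E^{1/4}=\eps^{1/2}$ and $E^{1/3}=\eps^{2/3}$. They meet the Ekman layers in corners of size $\eps$. In our scaling the outer layer is nonlinear; see \cite{WS,vH,MF} for formal and experimental studies. We refer to \cite{CDGG} for a discussion of the open problem of vertical layers. As a first step towards it, Li, Ngo and Xu \cite{LNX} considered a half-space whose boundary is parallel to the axis. They derived a layer of Prandtl type, solved it for analytic data, and left the convergence open.

Without rotation, Prandtl's expansion was justified for analytic data by Sammartino and Caflisch \cite{SC}. See \cite{WWZ} for a proof by energy estimates and \cite{BNNT} for the inviscid limit in bounded plane domains. Because of the instabilities found in \cite{Gr}, some analyticity is natural. These results do not apply to \eqref{NS}, whose solutions are three-dimensional and have singular layers along the edges of $\Omega$. To our knowledge, no convergence result was known for this nonlinear regime with a no-slip vertical wall and a vanishing horizontal viscosity. In this paper we prove such a result.

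We write $u=(u_H,u_3)$, we let $J$ be the rotation by $\pi/2$, and $\nabla^\perp=J\nabla$. The outer flow solves
\begin{equation}\label{E}\tag{E}
\dd_tU+\sqrt2\,U+U\cdot\nabla U+\nabla P=f,\quad \dive U=0\ \text{ in }D,\qquad U\cdot n=0\ \text{ on }\dd D,
\end{equation}
where $n$ is the inner normal. Let $\omega=\curl U$, let $\dd_s$ be the derivative along $\tau=Jn$, and let $q=U\cdot\tau$ on $\dd D$. The vertical layer solves, on $\dd D\times\{Y>0\}$,
\begin{equation}\label{P}\tag{P}
\left\{\begin{aligned}
&\dd_t\Ucal+\sqrt2\,\Ucal+\Ucal\dd_s\Ucal+\Vcal\dd_Y\Ucal-\dd_Y^2\Ucal=\dd_tq+\sqrt2\,q+q\dd_sq,\\
&\dd_s\Ucal+\dd_Y\Vcal=0,\qquad \Ucal|_{Y=0}=\Vcal|_{Y=0}=0,\qquad \lim_{Y\to\infty}\Ucal=q .
\end{aligned}\right.
\end{equation}
Let $d(x)$ be the distance to $\dd D$ and $s(x)$ the nearest boundary point. In a fixed collar of $\dd D$ put
\[
U^P=\big((\Ucal-q)\tau\big)\big(t,s(x),d(x)/\sqrt\eps\big),\qquad \omega^P=\eps^{-1/2}\dd_Y\Ucal\big(t,s(x),d(x)/\sqrt\eps\big),
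\]
and extend these functions by zero. The Ekman layers are described by the matrix
\begin{equation}\label{m}
m(z)=M\Big(I-\frac{\cosh((z-\frac12)R/\eps)}{\cosh(R/2\eps)}\Big),\qquad R=\frac{I+J}{\sqrt2},\qquad M=\Big(I-2\eps R^{-1}\tanh\frac R{2\eps}\Big)^{-1}.
\end{equation}
Write $m=m_1I+m_2J$ and $B(z)=\int_0^zm_2$. Away from the lids, $m\approx I$ and $B\approx\eps(1-2z)/\sqrt2$.

The fluid is at rest at $t=-\infty$. Fix $\gamma>0$, $\theta\in(0,\pi/2)$, times $T<T_1$, and a complex neighbourhood $\mathcal O$ of $\overline D$. Let $\Sigma=\{t\in\mathbb C:|\arg(T_1-t)|<\theta\}$. We assume that
\begin{equation}\label{H}\tag{H}
f,\,a\ \text{ are holomorphic on }\Sigma\times\mathcal O,\ \text{ real for real }(t,x),\ \text{ and }\ |f|+|a|\le\kappa\,e^{2\gamma\re t}.
\end{equation}
The constants below depend only on $D,\gamma,\theta,T,T_1,\mathcal O$.

\begin{thm}\label{th1}
There is $\kappa_0>0$ such that, if \eqref{H} holds with $\kappa\le\kappa_0$, then \eqref{E} and \eqref{P} have classical solutions on $(-\infty,T]$ with $|U|+|\nabla U|\le C\kappa e^{\gamma t}$ and $|\Ucal-q|+|\dd_Y\Ucal|\le C\kappa e^{\gamma t-Y}$.
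\end{thm}

By a Leray solution we mean a weak solution in $L^\infty((-\infty,T];L^2)\cap L^2_{\rm loc}H^1_0$ which satisfies the energy inequality from almost every time on. Our main result is the following.

\begin{thm}\label{th2}
There are $\kappa_0,\eps_0>0$ with the following property. If \eqref{H} holds with $\kappa\le\kappa_0$, and $\eps\le\eps_0$, then \eqref{NS} has a unique Leray solution $u^\eps$ on $(-\infty,T]$. It is bounded and belongs to $C^1((-\infty,T];H^1_0)$. With the profiles of Theorem \ref{th1}, for all $t\le T$,
\begin{equation}\label{L2}
\norm{u^\eps(t)-(U(t),0)}_{L^2(\Omega)}\le C\kappa e^{\gamma t}\,\eps^{1/4},
\end{equation}
and, almost everywhere in $\Omega$,
\begin{align}
\big|u^\eps_H-m(z)(U+U^P)\big|&\le C\kappa e^{\gamma t}\Big(\eps^{1/2}+\frac{\eps^{2/3}}{\sqrt{d+\eps}}\Big),\label{hor}\\
\big|u^\eps_3-B(z)(\omega+\omega^P)\big|&\le C\kappa e^{\gamma t}\,\frac{\eps^{7/6}}{d+\eps}.\label{ver}
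\end{align}
In particular both errors are $O(\eps^{1/6})$ in $L^\infty(\Omega)$.
\end{thm}

A first application involves no body force. If the container turns with angular velocity $(\eps^{-1}+a(t))/2$, the equations in its frame are \eqref{NS} with $f=-\frac12a'(t)Jx$.

\begin{cor}[Spin-up]\label{cor}
Let $a$ satisfy \eqref{H} with $\kappa$ small, and let $f=-\frac12a'Jx$. Then Theorem \ref{th2} holds with
\[
U=\omega(t)\nabla^\perp\psi_0,\qquad \omega(t)=-\int_{-\infty}^te^{-\sqrt2(t-t')}a'(t')\,dt',\qquad \Delta\psi_0=1,\quad\psi_0|_{\dd D}=0 .
\]
For any given $T$ this applies to $a(t)=a_\infty/(1+e^{-t})$, if $|a_\infty|$ is small enough independently of $\eps$.
\end{cor}

\begin{rem}
(i) The amplitude does not depend on $\eps$, so both \eqref{E} and \eqref{P} are fully nonlinear. By translation in time, the theorems hold for any $\kappa$ if $T$ is negative enough. A viscosity $\beta\eps$ reduces to \eqref{NS} by rescaling $u$ and $t$.

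(ii) The pumping $B(\omega+\omega^P)$ has size $\eps$ in the interior and $\eps^{1/2}$ in the $E^{1/4}$ layer. So \eqref{ver} justifies the Ekman suction law pointwise as soon as $d\gg\eps^{2/3}$, that is, outside the $E^{1/3}$ layer.

(iii) We bound the $E^{1/3}$ layer but do not identify its profile. We do not treat the Cauchy problem with prescribed data at a finite time. Analyticity in time and the start at $t=-\infty$ are essential to the proof, since they prevent the emission of fast inertial waves.
\end{rem}

The proof has three ingredients. First, we expand the solution in exponentials $e^{\lambda t}$ with $\lambda$ in a sector, in the spirit of Lyapunov's first method. The Stokes--Coriolis operator is then coercive, and the factor $1/\lambda$ compensates the loss of one derivative. Second, we measure analyticity only along horizontal, area preserving fields tangent to the wall. Their Lie derivatives commute exactly with the Coriolis force, and they do not see the corners. Conormal fields are a standard tool for the inviscid limit \cite{MR,WWZ}, and our norms are a form of Cauchy's majorants. Third, and this is the main point, we include the size of the Coriolis force in the norm of the remainder. Two quantitative forms of the Taylor--Proudman theorem, Lemmas \ref{normal} and \ref{TP}, then control the shear of the vertical layer and the nonlinear terms. No expansion of the $E^{1/3}$ layer or of the corner flow is needed. The Ekman layers are handled by Hardy's inequality, as in \cite{GM,M}.

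Section \ref{s2} describes the formal expansion. Theorem \ref{th1} is proved in Section \ref{s3}. In Section \ref{s4} we build an approximate solution and deduce Theorem \ref{th2} from uniform estimates, which are proved in Section \ref{s5}. Throughout, $\delta=\sqrt\eps$, $\norm\cdot$ is the $L^2$ norm, and the constants in $\lesssim$ are independent of $\eps$, $\kappa$ and $\lambda$.

\section{Formal asymptotic expansion}\label{s2}

\subsection{Geometry of the wall}
Let $-\Delta h_0=1$ in $D$ and $h_0|_{\dd D}=0$. Let $g_0$ be harmonic with boundary values $-\log|\nabla h_0|$, and put $h=h_0e^{g_0}$. By Hopf's lemma and analytic regularity \cite{MN}, $h$ is analytic on $\overline D$, it is comparable to $d$, and $\nabla h=n$ on $\dd D$. Define
\[
Z_0=\tau=\nabla^\perp h,\qquad Z_j=\nabla^\perp(x_jh),\quad j=1,2 .
\]
These fields are analytic, divergence-free and tangent to $\dd D$. We view them also as derivations. We have $Z_jh=\vartheta_jh$ with $\vartheta_j$ analytic and $\vartheta_0=0$, and
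\begin{equation}\label{span}
h\dd_1=x_2Z_0-Z_2,\qquad h\dd_2=Z_1-x_1Z_0 .
\end{equation}
Every horizontal vector $b$ satisfies $(|\nabla h|^2+h^2)b=(b\cdot\tau)\tau+h^2b+(b\cdot\nabla h)\nabla h$. Hence there are analytic fields $\alpha_j,\nu$ such that
\begin{equation}\label{dec}
b\cdot\nabla=\sum_j(\alpha_j\cdot b)Z_j+(b\cdot\nabla h)\,\nu\cdot\nabla,
\end{equation}
and $h\nu\cdot\nabla$ is itself an analytic combination of the $Z_j$.

\subsection{The Ekman layers}
Put $\zeta=\eps+z(1-z)$. Since $R^2=J$, formula \eqref{m} gives
\[
m(0)=m(1)=0,\qquad \int_0^1m=I,\qquad Jm-\eps^2m''=JM,\qquad M=I+2\eps R^{-1}+O(\eps^2).
\]
In particular $B(0)=B(1)=0$. The exponential decay of the layers gives
\begin{equation}\label{mb}
|m-I|\lesssim\eps+(\eps/\zeta)^2,\qquad \zeta|m'|\lesssim(\eps/\zeta)^2,\qquad |\dd_z^jB|\lesssim\eps\zeta^{-j}\quad(j\le2).
\end{equation}
For a plane field $G(x)$ we obtain
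\begin{equation}\label{ekman}
(\eps^{-1}J-\eps\dd_z^2)(mG)=\sqrt2\,G+(\eps^{-1}+\sqrt2)JG+O(\eps)G .
\end{equation}
If $G=\nabla^\perp\psi$, then $JG=-\nabla\psi$. Moreover $(mG,B\curl G)$ is divergence-free, because $\dive(JG)=-\curl G$.

\subsection{The vertical layers}
By \eqref{ekman}, the columnar part of the flow should solve the plane Navier--Stokes equations with friction $\sqrt2$. This leads to \eqref{E} and \eqref{P}. The Coriolis force of a columnar flow is absorbed exactly by the pressure, so \eqref{P} contains no unknown pressure, unlike the system of \cite{LNX}.

The vorticity of this layer pumps a vertical velocity of size $\delta$, which does not vanish on the wall. It must be removed by a three-dimensional layer. The curl of the steady linear equations is $\dd_zu=-\eps^2\Delta\curl u$. It associates with the vertical scale $\zeta$ the horizontal scale
\begin{equation}\label{ell}
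\ell(z)=(\eps^2\zeta)^{1/3},\qquad \eps\le\ell\le\zeta .
\end{equation}
This is the $E^{1/3}$ layer, which narrows to the width $\eps$ at the lids.

\section{Well-posedness of the boundary layer system}\label{s3}

\subsection{Conormal analytic norms}
For a word $\alpha\in\{0,1,2\}^k$ put $|\alpha|=k$ and $Z^\alpha=Z_{\alpha_1}\cdots Z_{\alpha_k}$. Leibniz' formula is a sum over the $2^k$ splittings $\alpha=\beta\sqcup\beta'$ into complementary subwords. For a normed space $X$ and $p\ge1$, define
\[
|g|_{X,p}=\sup_{k\ge0}\frac{\rho^k}{(p)_k}\sum_{|\alpha|=k}\norm{Z^\alpha g}_X,\qquad (p)_k=p(p+1)\cdots(p+k-1).
\]
This norm decreases with $p$. The small number $\rho>0$ is fixed below.

\begin{lem}\label{rules}
\textup{(i)} $|Z_jg|_{X,p+1}\le(p/\rho)|g|_{X,p}$. The same bound holds if $Z_j$ is applied after $Z^\alpha$.

\textup{(ii)} If $\norm{gg'}_{X''}\le C\norm g_X\norm{g'}_{X'}$, then $|gg'|_{X'',p+p'}\le C|g|_{X,p}|g'|_{X',p'}$.

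\textup{(iii)} Let $A_\beta:X\to X'$ satisfy $\sum_{|\beta|=k}\norm{A_\beta}\le C_0^{k+1}k!$ for $k\ge1$, and let $C_0\rho\le1/2$. Then
\[
\frac{\rho^k}{(p)_k}\sum_{|\alpha|=k}\ \sum_{\alpha=\beta\sqcup\beta',\ \beta\ne\emptyset}\norm{A_\beta Z^{\beta'}g}_{X'}\le2C_0^2\rho\,|g|_{X,p}.
\]
\end{lem}

\begin{proof}
Use respectively $(p)_{k+1}=p\,(p+1)_k$, the identity $\sum_j\binom kj(p)_j(p')_{k-j}=(p+p')_k$, and the inequality $\binom kj\,j!\,(p)_{k-j}\le(p)_k$.
\end{proof}

By Cauchy's inequalities, the iterated commutators of the $Z_j$ with a differential operator with analytic coefficients satisfy the hypothesis of (iii). The same is true of division by $h$, since $Z_jh=\vartheta_jh$. We shall use two consequences.

First, such operators act on the norms $|\cdot|_{X,p}$ as they act on the spaces $X$. In particular, let $L_jv=Z_j\cdot\nabla v-v\cdot\nabla Z_j$ be the Lie derivative. For vector fields we define $|\cdot|_{X,p}$ with $L^\alpha$ in place of $Z^\alpha$. When smooth functions act on $X$ by multiplication, this is equivalent to the componentwise norm.

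Second, suppose that a linear boundary value problem is an isomorphism $X\to X'$, that the $Z_j$ preserve its boundary conditions, and that its commutators satisfy (iii). Then its inverse is bounded for the norms $|\cdot|_{\cdot,p}$. Indeed, difference quotients along the flows of the $Z_j$ show that $Z^\alpha g\in X$. The commutators involve only shorter words, and they are absorbed by induction on $|\alpha|$ if $\rho$ is small. We call this the \emph{commutation principle}. It is used for finitely many problems, and we fix $\rho$ accordingly, independently of $p$, $\eps$ and $\lambda$.

\subsection{Superpositions of exponentials}
After a translation in time, $T<0<T_1$. Let $\Gamma=\{\gamma+re^{\pm i(\pi-\theta)/2}:r\ge0\}$. The transform $\int_{-\infty}^0e^{-\lambda t}f(t)\,dt$ extends, by rotation of the path, to $|\arg(2\gamma-\lambda)|<\pi/2+\theta$, and it is $O(\kappa)$ on $\Gamma$. Laplace inversion for functions holomorphic in a sector \cite[\S2.6]{ABHN} gives
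\begin{equation}\label{lap}
f(t)=\int_\Gamma e^{\lambda t}\hat f(\lambda)\,|d\lambda|\quad(t<0),\qquad \sup_{\mathcal O}|\hat f(\lambda)|\lesssim\kappa,
\end{equation}
and similarly for $a$.

Let $\Lambda=\bigsqcup_{k\ge1}\Gamma^k$, with the product arclength measures. For $\sigma\in\Lambda$, let $\lambda=\lambda(\sigma)$ be the sum of its entries. Then
\begin{equation}\label{sector}
\re\lambda\ge\gamma,\qquad |\lambda|\lesssim\re\lambda .
\end{equation}
We look for each unknown in the form $g(t)=\int_\Lambda e^{\lambda t}g(\sigma)\,d\sigma$, and we work with the amplitude $g(\sigma)$. Then $\dd_t$ is multiplication by $\lambda$, and a product has the amplitude $\sum g'(\sigma')g''(\sigma'')$, the sum being over the ways of cutting $\sigma$ into $(\sigma',\sigma'')$. Our amplitudes are determined recursively in $k$, so they are measurable. The construction respects complex conjugation, so $g(t)$ is real. For norms $X_\lambda$ which may depend on $\lambda$, put
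\[
\am g_X=\int_\Lambda|\lambda|^{N}e^{T\re\lambda}\,|g(\sigma)|_{X_\lambda,p(\lambda)}\,d\sigma,\qquad p(\lambda)=K\re\lambda-6,
\]
where $N\ge10$ and $K\gamma\ge7$. This norm controls $e^{-\gamma t}g(t)$ for $t\le T$. Since $T<0$, \eqref{lap} gives $\am f_{H^9}+\am a_{\mathbb C}\lesssim\kappa$ for all $K$ and $N$.

If $\lambda=\lambda'+\lambda''$, then $p(\lambda)=p'+p''+6$, where $p'=p(\lambda')$ and $p''=p(\lambda'')$. Also $|\lambda|$ is comparable to $\max(|\lambda'|,|\lambda''|)$. Therefore, for a bilinear map $\mathcal Q$,
\begin{equation}\label{tame}
|\mathcal Q(g',g'')|_{X_\lambda,p'+p''+6}\le A\min(|\lambda'|,|\lambda''|)^5|g'|_{X'_{\lambda'},p'}|g''|_{X''_{\lambda''},p''}
\end{equation}
implies $\am{\mathcal Q(g',g'')}_X\lesssim A\am{g'}_{X'}\am{g''}_{X''}$. By Lemma \ref{rules}(i), each $Z_j$ costs a factor $|\lambda|$ and one unit of the index $p$.

A linear operation which costs finitely many $Z_j$ and powers of $\lambda$ is bounded, provided that we increase $K$ and decrease $N$. We do this finitely many times in constructing the approximate solution, and we start with $N$ so large that $N\ge10$ at the end. With this convention, $g=O_X(A)$ means $\am g_X\lesssim\kappa A$. For a positive function $\mu$, we write $g=O(\mu)$ if $g=O_X(1)$ for the norm $\norm g_X=\norm{g/\mu}_{L^\infty}$.

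\subsection{Proof of Theorem \ref{th1}}
{\bf The outer flow.} Let $k=4$ or $k=8$. For $\omega\in H^k(D)$, let $\Delta\psi=\omega$ and $\psi|_{\dd D}=0$, and put $q=\psi/h$. Then $\psi\in H^{k+2}$ and $q\in H^{k+1}$. The conormal versions of these bounds follow from the commutation principle. We have
\[
\nabla^\perp\psi\cdot\nabla=qZ_0+\nabla^\perp q\cdot h\nabla .
\]
By \eqref{span}, and since $H^k$ is an algebra,
\begin{equation}\label{eb}
\big|(\lambda+\sqrt2)^{-1}\nabla^\perp\psi'\cdot\nabla\omega''\big|_{H^k,p'+p''+1}\lesssim\frac{p''}{|\lambda|}|\omega'|_{H^k,p'}|\omega''|_{H^k,p''}.
\end{equation}
As $p''\lesssim|\lambda|$, \eqref{tame} holds. For small $\kappa$, the contraction principle gives a solution $\omega=O_{H^8}(1)$ of
\[
(\dd_t+\sqrt2)\omega+\nabla^\perp\psi\cdot\nabla\omega=\curl f .
\]
Then $U=\nabla^\perp\psi=q\tau+h\nabla^\perp q$ solves \eqref{E}, and $q=O_{W^{7,\infty}}(1)$.

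{\bf The layer.} To avoid cut-offs, which are not analytic, we solve the layer equation for all $x\in\overline D$. Put $\Phi=\int_0^Yu^B\,dY'$ and consider
\begin{equation}\label{PB}
\left\{\begin{aligned}
&(\dd_t+\sqrt2-\dd_Y^2)u^B+(q+u^B)Z_0u^B+u^BZ_0q-(YZ_0q+Z_0\Phi)\dd_Yu^B=0,\\
&u^B|_{Y=0}=-q .
\end{aligned}\right.
\end{equation}
For functions of $(x,Y)$ we form the conormal norms with the four fields
\[
\tilde Z_j=Z_j+\vartheta_jY\dd_Y\quad(j=0,1,2),\qquad\tilde Z_3=Y\dd_Y .
\]
Lemma \ref{rules} remains valid, and
\begin{equation}\label{lift}
Z^\alpha\big[G(x,h/\delta)\big]=(\tilde Z^\alpha G)(x,h/\delta).
\end{equation}
Let $\norm G_{\mathcal P}=\max_{|\beta|\le7}\norm{e^Y\dd_x^\beta G}_{L^\infty}$. The root $\mu=\sqrt{\lambda+\sqrt2}$ satisfies $\re\mu\ge2^{1/4}$, and so $\re\mu-1\gtrsim|\lambda|^{1/2}$. The Dirichlet Green function of $\mu^2-\dd_Y^2$ is bounded by $|\mu|^{-1}e^{-\re\mu|Y-Y'|}$. Hence the bounded solution of $(\mu^2-\dd_Y^2)G=F$, $G|_{Y=0}=g$, satisfies
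\[
\norm G_{\mathcal P}+|\lambda|^{-1}\norm{\dd_Y^2G}_{\mathcal P}\lesssim|\lambda|^{-1}\norm F_{\mathcal P}+\norm g_{W^{7,\infty}} .
\]
The commutators of the $\tilde Z_j$ with $\dd_Y^2$ are analytic multiples of $\dd_Y^2$, so the commutation principle applies. Here the difference quotients are taken without the weight $e^Y$, which is then recovered from the equation.

Write the last term of \eqref{PB} as $(Z_0q+Y^{-1}Z_0\Phi)\tilde Z_3u^B$. The average $Y^{-1}\int_0^Y$ commutes with all the $\tilde Z_j$. Each quadratic term thus carries at most one field on each factor. After inversion it costs $|\lambda'||\lambda''|/|\lambda|\lesssim\min(|\lambda'|,|\lambda''|)$, and \eqref{tame} holds. The contraction principle gives $u^B=O_{\mathcal P}(1)$. The same bound holds for $\dd_Y^2u^B$ and, by interpolation, for $\dd_Yu^B$. On $\dd D$ we have $Z_0=\dd_s$, and $\Ucal=q+u^B$, $\Vcal=-YZ_0q-Z_0\Phi$ solve \eqref{P}. \qed

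\medskip
We need one more profile, the response of the outer flow to the displacement $\Phi_\infty=\int_0^\infty u^B\,dY$. Since $\int_0^\infty Y\dd_YG\,dY=-\int_0^\infty G\,dY$, Lemma \ref{rules}(iii) gives $\Phi_\infty=O_{W^{7,\infty}}(1)$. We look for $W=\nabla^\perp(\Phi_\infty+\psi^1)$, with $\psi^1|_{\dd D}=0$, such that
\begin{equation}\label{W}
(\dd_t+\sqrt2)\curl W+U\cdot\nabla\curl W+W\cdot\nabla\omega=0 .
\end{equation}
This is a linear equation for $\Delta\psi^1$ with a source $O_{H^4}(1)$. By \eqref{eb} with $k=4$, it is solved by a Neumann series. We obtain $\psi^1=hq^1$ with $q^1=O_{W^{3,\infty}}(1)$.

\section{Justification of the expansion}\label{s4}

\subsection{The columnar flow}
From now on profiles are evaluated at $Y=h/\delta$, and $\ee=e^{-h/2\delta}$. By \eqref{lift}, the product of a polynomial in $Y$ and a profile $O_{\mathcal P}(1)$ is $O(\ee)$. The same holds for the derivatives of $u^B$ used below. Indeed, commuting $\tilde Z_j$ with $\dd_x$ produces only $\dd_x$ and $Y\dd_Y$, at the cost of finitely many conormal derivatives. Define
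\[
U^\eps=\nabla^\perp\psi^\eps,\qquad \psi^\eps=\psi+\delta\Phi+\delta\psi^1(1-e^{-Y})=h\big[q+Y^{-1}\Phi+\delta q^1(1-e^{-Y})\big].
\]

\begin{lem}\label{2D}
The field $U^\eps$ vanishes on $\dd D$, and
\[
U^\eps=O(1),\quad U^\eps=O(h/\delta),\quad U^\eps\cdot\nabla h=O(h),\quad \nabla^jU^\eps=O(1+\delta^{-j}\ee)\quad(j=1,2).
\]
Modulo a gradient, $(\dd_t+\sqrt2-\eps\Delta)U^\eps+U^\eps\cdot\nabla U^\eps-f=O(\eps+\delta\ee)$.
\end{lem}

\begin{proof}
The bracket in $\psi^\eps$ vanishes on $\dd D$, so $U^\eps$ does. We have $U^\eps=U+\delta W+U^l$, where
\[
U^l=u^B\tau+\delta\Big(\nabla_x^\perp(\Phi-\Phi_\infty)-q^1(1-Y)e^{-Y}\tau-\delta Ye^{-Y}\nabla^\perp q^1\Big).
\]
This formula and $U^\eps\cdot\nabla h=-Z_0\psi^\eps$ give the bounds. They also give
\[
U^\eps=(q+u^B)\tau+O(\delta+h),\qquad \delta^{-1}U^\eps\cdot\nabla h=-YZ_0q-Z_0\Phi+O(h).
\]
By \eqref{E} and \eqref{W}, the residual of $U+\delta W$ is a gradient plus $O(\eps)$. Next, $|\nabla h|^2=1+O(h)$, and $h=\delta Y$ times a decaying profile is $O(\delta\ee)$. Hence \eqref{PB} yields
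\[
(\dd_t+\sqrt2-\eps\Delta)U^l+U^\eps\cdot\nabla U^l+U^l\cdot\nabla(U+\delta W)=(u^B+2q)u^B\,\tau\cdot\nabla\tau+O(\delta\ee).
\]
As $|\tau|=1$ on $\dd D$, the field $\tau\cdot\nabla\tau$ is an analytic multiple of $\nabla h$ up to $O(h)$. The right-hand side is thus $G\nabla h+O(\delta\ee)$ for a decaying profile $G$. Finally $G\nabla h=-\nabla(\delta\int_Y^\infty G)+O(\delta\ee)$.
\end{proof}

\subsection{The approximate solution}
Let $V=\{v\in H^1_0(\Omega;\mathbb C^3):\dive v=0\}$ and
\[
\norm\varphi_\lambda^2=|\lambda|\norm\varphi^2+\eps\norm{\nabla\varphi}^2 .
\]
Let $V^*_\lambda$ be the dual of $(V,\norm\cdot_\lambda)$. Gradients vanish in this space. On it we set $(L_jF)(\varphi)=-F(L_j\varphi)$, for compactly supported smooth $\varphi\in V$. Hardy's inequality $\norm{\varphi/h}+\norm{\varphi/\zeta}\lesssim\norm{\nabla\varphi}$ in $H^1_0$ gives
\begin{equation}\label{hardy}
\norm F_{V^*_\lambda}\lesssim\min\big(\norm F,\ \delta^{-1}\norm{hF},\ \delta^{-1}\norm{\zeta F}\big).
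\end{equation}
Since $L_j$ acts on $F$ as $Z_j$ plus an analytic matrix, \eqref{hardy} also holds for the conormal norms.

For $b\in V$, the vertical average $\bar b=(\int_0^1b_H\,dz,0)$ is divergence-free, and $L_j\bar b=\overline{L_jb}$. We measure transport coefficients by
\[
\norm b_\Bcal=\norm{\bar b}_{L^\infty}+\sum_j\norm{L_j\bar b}_{L^\infty}+\Big\Vert\frac{\nabla\bar b}{\delta^{-1}+\delta/h}\Big\Vert_{L^\infty}+\sup_{\varphi\in H^1_0}\frac{\big\Vert\,|b-\bar b|\,\varphi\big\Vert}{\delta\norm\varphi_1}.
\]
With $\ell$ as in \eqref{ell} and $\eta=B(z)e^{-h/\ell(z)}$, define
\[
u^a=(mU^\eps,\,B\curl U^\eps)+u^c,\qquad u^c=-\big(\dd_z\eta\,JU^\eps,\ \curl(\eta U^\eps)\big).
\]
Both terms are divergence-free. On the lids, $m$, $B$, $\eta$ and $\dd_z\eta$ vanish. On the wall, $U^\eps$ vanishes and $(B-\eta)U^\eps$ has a double zero. So $u^a\in V$. Moreover $\overline{u^a}=(U^\eps,0)$.

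\begin{prop}\label{app}
We have $u^a=O_\Bcal(1)$, and the residual
\[
\mathcal R=\dd_tu^a-\eps\Delta u^a+u^a\cdot\nabla u^a+(\eps^{-1}+a)e_3\times u^a-(f,0)
\]
satisfies $\mathcal R=O_{V^*}(\eps^{2/3})$.
\end{prop}

\begin{proof}
Cauchy's inequalities give $\sum_{|\alpha|=k}|Z^\alpha e^{-h/\ell}|\le C^{k+1}k!\,e^{-h/2\ell}$ uniformly in $\ell$. They give similar bounds after multiplication by powers of $h/\ell$. By \eqref{mb}, $\eta$ has size $\eps$. Each of its first two vertical derivatives costs $\zeta^{-1}$, and each horizontal derivative costs $\ell^{-1}$. With $\mathfrak k=e^{-h/4\ell}$, Lemma \ref{2D} therefore gives
\begin{equation}\label{uc}
u^c_H=O(\delta\ell\zeta^{-1}\mathfrak k),\qquad u^c=O(\delta\mathfrak k),\qquad \nabla u^c=O(\delta\ell^{-1}\mathfrak k).
\end{equation}
We have $\int_D\mathfrak k^2dx\lesssim\ell$, $\int_0^1\ell^{-1}dz\lesssim\eps^{-2/3}$ and $\int_0^1\ell^5\zeta^{-2}dz\lesssim\eps^{10/3}$. Hence
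\begin{equation}\label{uc2}
\delta\nabla u^c=O_{L^2}(\eps^{2/3}),\qquad hu_H^c=O_{L^2}(\eps^{13/6}).
\end{equation}
Write $u^a=(mU^\eps,0)+\tilde u$. Lemma \ref{2D} shows that $\nabla U^\eps=O_{L^2}(\delta^{-1/2})$ and $\nabla^2U^\eps=O_{L^2}(\delta^{-3/2})$. Together with \eqref{mb} and \eqref{uc}, this gives
\begin{equation}\label{ut}
\tilde u=O(\eps+\delta\ee),\qquad\tilde u=O_{L^2}(\eps^{3/4}),\qquad\delta\nabla\tilde u=O_{L^2}(\eps^{2/3}).
\end{equation}
In particular $u^a-\overline{u^a}=O(\delta+\eps/\zeta)$. Hardy's inequality and Lemma \ref{2D} give $u^a=O_\Bcal(1)$.

By \eqref{ekman} and Lemma \ref{2D}, modulo gradients, $\mathcal R=O(\eps+\delta\ee)+\mathcal R_1+\dots+\mathcal R_4$, where
\begin{align*}
\mathcal R_1&=(\dd_t+aJ-\eps\Delta_H)(m-I)U^\eps+mU^\eps\cdot\nabla_H(mU^\eps)-U^\eps\cdot\nabla U^\eps,\\
\mathcal R_2&=(\dd_t-\eps\Delta)\tilde u+(\eps^{-1}+a)e_3\times u^c,\\
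\mathcal R_3&=u^a\cdot\nabla\tilde u,\\
\mathcal R_4&=u^c_H\cdot\nabla_H(mU^\eps)+\tilde u_3\,m'U^\eps .
\end{align*}
The term $O(\eps+\delta\ee)$ is $O_{L^2}(\eps^{3/4})$. We estimate the others in $V^*$ by means of \eqref{hardy}.

For $G=G(x)$, the product $(\eps+(\eps/\zeta)^2)G$ has dual norm at most $C\eps\norm G$. So $\mathcal R_1$ has size $\eps\delta^{-1/2}=\eps^{3/4}$.

In $\mathcal R_2$, the viscous term is bounded by $\delta\norm{\nabla\tilde u}$. The fast Coriolis term is bounded by $\eps^{-1}\delta^{-1}\norm{hu^c_H}$. Both have size $\eps^{2/3}$, and the remaining terms have size $\eps^{3/4}$.

In $\mathcal R_3$, by \eqref{dec}, $U^\eps\cdot\nabla$ is a combination of the $Z_j$ with coefficients $O(1)$. This part has size $\eps^{3/4}$. The rest, $(u^a-\overline{u^a})\cdot\nabla\tilde u$, is bounded by $\delta\norm{\nabla\tilde u}$.

In $\mathcal R_4$, the first term is bounded by $\delta^{-2}\norm{hu_H^c}$, of size $\eps^{7/6}$. The second is bounded by $\delta^{-1}\norm{(\eps/\zeta)^2(\eps+\delta\ee)}\lesssim\eps^{3/4}$.
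\end{proof}

\subsection{The remainder}
Let $X_\lambda$ be the space $V$ with the norm
\[
\slow v_\lambda=\norm v_\lambda+\eps^{-1}\norm{e_3\times v}_{V^*_\lambda}.
\]
The second term measures how far $v$ is from geostrophic balance. Let $\mathcal S$ act on amplitudes as the inverse of $\lambda-\eps\Delta+\eps^{-1}e_3\times{}:V\to V^*$.

\begin{prop}\label{key}
Uniformly in $\eps$,
\begin{align}
\am{\mathcal SF}_X&\lesssim\am F_{V^*},\label{k1}\\
\am{b\cdot\nabla v+v\cdot\nabla b}_{V^*}&\lesssim\am b_\Bcal\am v_X,\label{k2}\\
\am{v'\cdot\nabla v''}_{V^*}&\lesssim\delta^{-1}\am{v'}_X\am{v''}_X .\label{k3}
\end{align}
Moreover, for $t\le T$,
\begin{equation}\label{k4}
|v(t)|\lesssim e^{\gamma t}\frac{\am v_X}{\sqrt{h+\eps}},\qquad |v_3(t)|\lesssim e^{\gamma t}\frac{\delta\am v_X}{h+\eps}.
\end{equation}
\end{prop}

We postpone the proof to Section \ref{s5} and first draw the consequences.

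\begin{proof}[\bf Proof of Theorem \ref{th2}]
Fix the pair $(K,N)$ reached in Proposition \ref{app}. The field $u^\eps=u^a+v$ solves \eqref{NS} if
\[
v=-\mathcal S\big(\mathcal R+a\,e_3\times v+u^a\cdot\nabla v+v\cdot\nabla u^a+v\cdot\nabla v\big).
\]
By Propositions \ref{app} and \ref{key}, the right-hand side has norm at most
\[
C\big(\kappa\eps^{2/3}+\kappa\am v_X+\delta^{-1}\am v_X^2\big).
\]
On the ball of radius $2C\kappa\eps^{2/3}$ its Lipschitz constant is $O(\kappa)$, because $\eps^{2/3}\le\delta$. For small $\kappa$ we obtain a solution with $\am v_X\lesssim\kappa\eps^{2/3}$. It is $C^1$ in time with values in $V$, and it is bounded by \eqref{k4}.

Estimate \eqref{L2} follows from \eqref{mb}, \eqref{ut} and $U^\eps-U=O(\delta+\ee)$. Next,
\[
U^\eps=U+u^B\tau+O(\delta),\qquad \curl U^\eps=\omega+\delta^{-1}\dd_Yu^B+O(\delta+\ee).
\]
In the collar, $|h-d|\lesssim d^2$. Replacing $(x,h/\delta)$ by $(s(x),d/\delta)$ thus changes $u^B\tau$ and $\dd_Yu^B$ by at most $C\kappa e^{\gamma t}\delta e^{-cd/\delta}$. Outside the collar these profiles are exponentially small. Finally $\eps(\delta+e^{-cd/\delta})+\delta\mathfrak k\lesssim\eps^{7/6}/(d+\eps)$. So \eqref{uc} and \eqref{k4} give \eqref{hor} and \eqref{ver}.

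Let $u$ be any Leray solution. Since $f\in L^1L^2$, the energy inequality gives $\nabla u\in L^2((-\infty,T]\times\Omega)$. By Poincar\'e's inequality there are times $t_k\to-\infty$, admissible in the energy inequality, with $\norm{u(t_k)}\to0$. The Coriolis term is skew, so the usual weak-strong estimate \cite{Se} holds:
\[
\norm{(u-u^\eps)(t)}^2\le\norm{(u-u^\eps)(t_k)}^2\exp\Big(\frac C\eps\int_{-\infty}^T\norm{u^\eps}_{L^\infty}^2\Big).
\]
The integral is finite, and hence $u=u^\eps$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
By Cauchy's inequality, $f$ satisfies \eqref{H} in a smaller sector, with $C\kappa$ in place of $\kappa$. Since $\curl f=-a'$ does not depend on $x$, neither does $\omega$, and the formula follows. In the example, take $\gamma=1/2$ and $\theta$ so small that $\overline\Sigma$ avoids the poles of $a$.
\end{proof}

\section{Uniform energy estimates}\label{s5}

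We prove Proposition \ref{key} through four lemmas. They concern a single frequency $\lambda$ satisfying \eqref{sector}.

\begin{lem}\label{res}
Let $A\in\mathbb R$, and let $v\in V$ solve $(\lambda-\eps\Delta+Ae_3\times)v=F$ in $V^*$. Then, uniformly in $A$ and $p$,
\[
|v|_{(V,\norm\cdot_\lambda),p}+|Ae_3\times v|_{V^*_\lambda,p}\lesssim|F|_{V^*_\lambda,p}.
\]
Also $\sum_{|\alpha|\le4}\norm{L^\alpha v}_\lambda\lesssim\sum_{|\alpha|\le4}\norm{L^\alpha F}_{V^*_\lambda}$.
\end{lem}

\begin{proof}
Put $Q(v,\varphi)=\int\lambda v\cdot\varphi+\eps\nabla v:\nabla\varphi$ and $\mathcal C(v,\varphi)=\int\det(v_H,\varphi_H)$. Denote complex conjugation by a star. By \eqref{sector},
\[
\re\,(Q+A\mathcal C)(v,v^*)\gtrsim\norm v_\lambda^2 .
\]
So the problem is an isomorphism $V\to V^*_\lambda$, uniformly in $A$.

The flows of the $Z_j$ preserve $\Omega$, the variable $z$ and the horizontal area. They therefore preserve $V$ and the form $\mathcal C$. Differentiating the transported equation gives
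\[
(Q+A\mathcal C)(L^\alpha v,\varphi)=(L^\alpha F)(\varphi)-\sum_{\alpha=\beta\sqcup\beta',\ \beta\neq\emptyset}Q_\beta(L^{\beta'}v,\varphi).
\]
Here $Q_\beta$ is the sum of $\lambda$ times a form of order zero and $\eps$ times a form of order at most one in each argument. Its coefficients are derivatives of the analytic metric and Christoffel symbols along the flows. Thus $Q_\beta:V\to V^*_\lambda$ satisfies the hypothesis of Lemma \ref{rules}(iii), uniformly in $\lambda$ and $\eps$. The commutation principle bounds $v$, and the displayed equation then bounds $A\mathcal C(L^\alpha v,\cdot)$. The last assertion follows by a finite induction.
\end{proof}

Put $\nn_\lambda(v)=\slow v_\lambda+|\lambda|^{-1}\sum_j\norm{L_jv}_\lambda$. The next lemma shows that the velocity normal to the wall is almost columnar. It is what tames the shear $\delta^{-1}$ of the vertical layer.

\begin{lem}\label{normal}
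For $v\in V$, the function $\xi=(v-\bar v)_H\cdot\nabla h$ satisfies $\norm\xi\lesssim\delta|\lambda|^{1/2}\nn_\lambda(v)$.
\end{lem}

\begin{proof}
Let $v_N=v_H\cdot\nabla h$ and $G=\int_0^z\xi$. Then $G$ vanishes on $\dd\Omega$. Let $\chi(z)$ be a cut-off equal to $0$ within distance $\eps$ of the lids and to $1$ beyond distance $2\eps$, with $|\chi^{(j)}|\lesssim\eps^{-j}$. The field
\[
\varphi=\big(\dd_z(\chi G)\,\tau,\ -\chi Z_0G\big)
\]
belongs to $V$. We have $Z_0v_N=(L_0v)_H\cdot\nabla h$. Within distance $2\eps$ of the lids, the $L^2$ norm of $G$ is at most $C\eps\norm\xi$, and likewise for its horizontal derivatives. Hence, writing $\nn=\nn_\lambda(v)$,
\[
\norm\varphi_\lambda\lesssim\norm v_\lambda+\norm{L_0v}_\lambda+\delta^{-1}\norm\xi\lesssim|\lambda|\nn+\delta^{-1}\norm\xi .
\]
Since $Jv_H\cdot\tau=v_N$,
\[
\int(e_3\times v)\cdot\varphi^*=\int v_N\,\dd_z(\chi G^*)=\norm\xi^2+\int\dd_zv_N\,(1-\chi)G^* .
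\]
The left-hand side is at most $\eps\nn\norm\varphi_\lambda$ in modulus. The last integral is at most $C\eps\norm{\dd_zv}\norm\xi\lesssim\delta\nn\norm\xi$. Thus $\norm\xi^2\lesssim\eps|\lambda|\nn^2+\delta\nn\norm\xi$, which proves the lemma.
\end{proof}

\begin{lem}\label{transport}
For $b,v\in V$ and any $\varphi\in H^1_0(\Omega)^3$,
\[
\Big|\int(b\cdot\nabla v)\cdot\varphi\Big|+\Big|\int(v\cdot\nabla b)\cdot\varphi\Big|+\int|b||v||\varphi|\lesssim\norm b_\Bcal\,\nn_\lambda(v)\norm\varphi_\lambda .
\]
\end{lem}

\begin{proof}
Normalise $\norm b_\Bcal=1$. The fields $b-\bar b$ and $v$ are divergence-free. After an integration by parts in the first two integrals, the contribution of $b-\bar b$ is bounded by
\[
\big\Vert|b-\bar b||v|\big\Vert\,(\norm{\nabla\varphi}+\norm\varphi)\lesssim\norm v_1\norm\varphi_1\lesssim\norm v_\lambda\norm\varphi_\lambda .
\]
The contribution of $\bar b$ to the third integral is at most $\norm v\norm\varphi$.

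Write $\bar b_H=\nabla^\perp\psi_b$ with $\psi_b|_{\dd D}=0$. Then $\bar b_H\cdot\nabla h=-Z_0\psi_b$ vanishes on $\dd D$, and $\nabla^\perp Z_0\psi_b=(L_0\bar b)_H$. So $|\bar b_H\cdot\nabla h|\lesssim h$. The same identity for $\bar v$, with Hardy's inequality, gives $\norm{\bar v_H\cdot\nabla h/h}\lesssim\norm{L_0v}$. By \eqref{dec},
\[
|\bar b\cdot\nabla v|+|v\cdot\nabla\bar b|\lesssim|v|+\sum_j|L_jv|+\frac{|\bar v_H\cdot\nabla h|}h+|\xi|\Big(\frac1\delta+\frac\delta h\Big).
\]
The first three terms have $L^2$ norm at most $C|\lambda|^{1/2}\nn_\lambda(v)$. By Lemma \ref{normal}, so has $\xi/\delta$. We pair them with $\norm\varphi\le|\lambda|^{-1/2}\norm\varphi_\lambda$. The last term contributes $\delta\norm\xi\norm{\varphi/h}\lesssim\norm v\norm\varphi_\lambda$.
\end{proof}

The last lemma shows that every field of size $\delta$ in the norm of the remainder, with four conormal derivatives, is an admissible transport coefficient. It covers the $E^{1/3}$ layer and the corners at once.

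\begin{lem}\label{TP}
Let $v\in V$ and $\mathcal N=\sum_{|\alpha|\le4}\slow{L^\alpha v}_1$. Then
\[
\norm v_\Bcal\lesssim\frac{\mathcal N}\delta,\qquad |v|\lesssim\frac{\mathcal N}{\sqrt{h+\eps}},\qquad |v_3|\lesssim\frac{\delta\mathcal N}{h+\eps}.
\]
\end{lem}

\begin{proof}
Normalise $\mathcal N=1$. For dyadic $\mu$, put $S_\mu=\{\mu<h\le2\mu\}$ and $S_\mu^*=\{\mu/2<h<4\mu\}$, both subsets of $D$. Near $\dd D$ the $Z_j$ span $\dd_s$ and $h\dd_h$. Sobolev's inequality in the variables $(s,h/\mu)$, or in $x$ when $\mu\sim1$, gives
\begin{equation}\label{sob}
\sup_{S_\mu}|g|\lesssim\mu^{-1/2}\norm g_{\mathcal H},\qquad \norm g_{\mathcal H}^2=\sum_{|\alpha|\le2}\norm{Z^\alpha g}^2_{L^2(S_\mu^*)} .
\end{equation}
We write $\norm\cdot_{2,\mu}$ and $\norm\cdot_{\infty,\mu}$ for the norms of $L^2(0,1;\mathcal H)$ and $L^\infty(0,1;\mathcal H)$. In one variable,
\begin{equation}\label{1d}
\norm g_{\infty,\mu}^2\lesssim\norm g_{2,\mu}\big(\norm g_{2,\mu}+\norm{\dd_zg}_{2,\mu}\big),\qquad
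\norm{\dd_zg}_{2,\mu}\lesssim\eps^{-1}\norm g_{2,\mu}+\eps\norm{\dd_z^2g}_{2,\mu}.
\end{equation}
The energy norm and Hardy's inequality give
\begin{equation}\label{en}
\norm v_{2,\mu}\lesssim\min(1,\mu/\delta),\qquad\norm{\nabla v}_{2,\mu}\lesssim\delta^{-1}.
\end{equation}

\noindent{\bf Step (a): the average.} By \eqref{sob}, $|\nabla\bar v|+\sum_j|\nabla L_j\bar v|\lesssim\delta^{-1}h^{-1/2}$. Integrating from the wall gives $|\bar v|+\sum_j|L_j\bar v|\lesssim\delta^{-1}$. Since $h^{-1/2}\le\delta^{-1}+\delta/h$, the first three terms of $\norm v_\Bcal$ are at most $C/\delta$.

\smallskip
\noindent{\bf Step (b): splitting on each shell.} We claim that on $S_\mu^*\times(0,1)$ we can write $v=v^\flat+v^\sharp$ with
\begin{equation}\label{split}
\norm{v^\sharp}_{2,\mu}\lesssim\delta,\qquad\Big\Vert v^\flat-\int_0^1v^\flat dz\Big\Vert_{\infty,\mu}^2\lesssim\frac\eps\mu,
\end{equation}
and that
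\begin{equation}\label{sup}
\norm v^2_{\infty,\mu}\lesssim\frac\mu{\mu+\eps},\qquad\norm{v_3}^2_{\infty,\mu}\lesssim\frac{\eps\mu}{(\mu+\eps)^2}.
\end{equation}
If $\mu\le\eps$, take $v^\flat=0$. Then \eqref{split} and \eqref{sup} follow from \eqref{en} and \eqref{1d}.

Now let $\mu\ge\eps$. Let $g\in V$ solve $(1-\eps\Delta)g=\eps^{-1}e_3\times v$ in $V^*$. Lemma \ref{res} with $A=0$ gives $\norm{L^\alpha g}_1\lesssim1$ for $|\alpha|\le4$. So $\varpi=\delta\curl g$ satisfies $\norm{Z^\alpha\varpi}\lesssim1$ for $|\alpha|\le4$. Since $\curl(e_3\times v)=-\dd_zv$, we have in the sense of distributions in $\Omega$
\[
\dd_zv=-\delta\varpi+\eps^{3/2}\Delta\varpi .
\]
Put $v^\sharp=\eps^{3/2}\dd_z\varpi$ and $v^\flat=v-v^\sharp$. Then $\dd_zv^\flat=-\delta\varpi+\eps^{3/2}\Delta_H\varpi$. By \eqref{span},
\begin{equation}\label{flat}
\norm{\dd_zv^\flat}_{2,\mu}\lesssim\delta+\eps^{3/2}\mu^{-2}\lesssim\delta^{-1}.
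\end{equation}
Hence $\norm{\dd_zv^\sharp}_{2,\mu}\lesssim\delta^{-1}$. The second inequality of \eqref{1d}, applied to $\eps^{3/2}\varpi$, gives $\norm{v^\sharp}_{2,\mu}\lesssim\delta$. It follows that $\norm{v^\sharp}_{\infty,\mu}\lesssim1$ and $\norm{v^\flat}_{2,\mu}\lesssim\min(1,\mu/\delta)$. By \eqref{1d}, Poincar\'e's inequality in $z$ and \eqref{flat},
\[
\Big\Vert v^\flat-\int_0^1v^\flat dz\Big\Vert_{\infty,\mu}^2\lesssim\min\Big(\frac\mu\delta,\norm{\dd_zv^\flat}_{2,\mu}\Big)\norm{\dd_zv^\flat}_{2,\mu}\lesssim\frac\mu\delta\cdot\frac{\eps^{3/2}}{\mu^2}+\delta^2\lesssim\frac\eps\mu .
\]
This proves \eqref{split} and the first bound of \eqref{sup}.

The third component $v_3^\sharp=\eps^2\dd_z(\dd_1g_2-\dd_2g_1)$ contains a horizontal derivative. Therefore $\norm{v_3^\sharp}_{2,\mu}\lesssim\eps^{3/2}/\mu$, and \eqref{1d} gives $\norm{v_3^\sharp}^2_{\infty,\mu}\lesssim\eps/\mu$. At $z=0$ we have $v_3^\flat=-v_3^\sharp$, and \eqref{split} bounds the oscillation of $v_3^\flat$ in $z$. So $\norm{v_3}^2_{\infty,\mu}\lesssim\eps/\mu$, and the claim is proved.

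\smallskip
\noindent{\bf Step (c): conclusion.} The pointwise bounds follow from \eqref{sup} and \eqref{sob}. By \eqref{split}, on $S_\mu\times(0,1)$,
\[
|v-\bar v|\lesssim\delta/h+r_\mu(z),\qquad\int_0^1r_\mu^2\,dz\lesssim\eps/\mu .
\]
For $\varphi\in H^1_0$, with norms on the right taken over $S_\mu\times(0,1)$,
\[
\frac\eps\mu\sup_z\norm{\varphi(\cdot,z)}^2_{L^2(S_\mu)}\lesssim\eps\norm{\varphi/h}\,\norm{\dd_z\varphi}.
\]
Summing over the shells gives
\[
\big\Vert|v-\bar v|\varphi\big\Vert^2\lesssim\eps\norm{\varphi/h}^2+\eps\norm{\varphi/h}\norm{\dd_z\varphi}\lesssim\norm\varphi_1^2 .
\]
So the last term of $\norm v_\Bcal$ is also at most $C/\delta$.
\end{proof}

\begin{proof}[\bf Completion of the proof of Proposition \ref{key}]
Estimate \eqref{k1} is Lemma \ref{res} with $A=\eps^{-1}$.

Applying $L^\alpha$ to the functional $\varphi\mapsto\int(b\cdot\nabla v)\cdot\varphi$ gives the sum, over $\alpha=\beta\sqcup\beta'\sqcup\beta''$, of
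\[
\int(L^{\beta'}b\cdot\nabla L^{\beta''}v)\cdot A_\beta\varphi+\int A'_\beta(L^{\beta'}b,L^{\beta''}v)\cdot\varphi .
\]
The tensors $A_\beta,A'_\beta$ are analytic and satisfy Cauchy bounds. The same formula holds with $b$ and $v$ exchanged. Let $b$ and $v$ have frequencies $\lambda'$ and $\lambda''$, and let $\lambda=\lambda'+\lambda''$. We apply Lemma \ref{transport} at frequency $\lambda''$ to each term, using $\norm\varphi_{\lambda''}\lesssim\norm\varphi_\lambda$. We then sum by Lemma \ref{rules}. The extra derivative in $\nn_{\lambda''}$ costs $p''/|\lambda''|\lesssim1$ and one unit of the index. Thus
\begin{equation}\label{bil}
|b\cdot\nabla v|_{V^*_\lambda,p'+p''+1}+|v\cdot\nabla b|_{V^*_\lambda,p'+p''+1}\lesssim|b|_{\Bcal,p'}|v|_{X_{\lambda''},p''}.
\end{equation}
With \eqref{tame}, this proves \eqref{k2}.

We have $\slow v_1\lesssim|\lambda|^{1/2}\slow v_\lambda$. Lemma \ref{TP}, applied to each $L^\alpha v$, and Lemma \ref{rules}(i) therefore give
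\[
|v|_{\Bcal,p(\lambda)+4}\lesssim\delta^{-1}|\lambda|^{9/2}|v|_{X_\lambda,p(\lambda)} .
\]
In $v'\cdot\nabla v''$ we use this bound for the factor of smaller frequency, and we take that factor as $b$ in \eqref{bil}, which holds for any index of $b$. The index increases by five in total. So \eqref{tame} holds with $A=C\delta^{-1}$, and \eqref{k3} follows.

Finally, the quantity $\mathcal N$ of the amplitude $v(\sigma)$ is at most $C|\lambda|^{9/2}|v(\sigma)|_{X_\lambda,p(\lambda)}$. Integrating the pointwise bounds of Lemma \ref{TP} over $\Lambda$ gives \eqref{k4}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABHN} W. Arendt, C. Batty, M. Hieber, F. Neubrander, \emph{Vector-valued Laplace Transforms and Cauchy Problems}, Birkh\"auser, 2001.
\bibitem{BNNT} C. Bardos, T. T. Nguyen, T. T. Nguyen, E. S. Titi, The inviscid limit for the 2d Navier--Stokes equations in bounded domains, arXiv:2111.14782.
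\bibitem{BDG} D. Bresch, B. Desjardins, D. G\'erard-Varet, Rotating fluids in a cylinder, \emph{Discrete Contin. Dyn. Syst.} 11 (2004).
\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher, E. Grenier, \emph{Mathematical Geophysics}, Oxford University Press, 2006.
\bibitem{CFG} J.-Y. Chemin, F. Fanelli, I. Gallagher, Ekman boundary layers in a domain with topography, arXiv:2407.17050.
\bibitem{GH} H. P. Greenspan, L. N. Howard, On a time-dependent motion of a rotating fluid, \emph{J. Fluid Mech.} 17 (1963).
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{GM} E. Grenier, N. Masmoudi, Ekman layers of rotating fluids, the case of well prepared initial data, \emph{Comm. Partial Differential Equations} 22 (1997).
\bibitem{vH} G. J. F. van Heijst, Spin-up phenomena in non-axisymmetric containers, \emph{J. Fluid Mech.} 206 (1989).
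\bibitem{LNX} W.-X. Li, V.-S. Ngo, C.-J. Xu, Boundary layer analysis for the fast horizontal rotating fluids, arXiv:1611.04896.
\bibitem{M} N. Masmoudi, Ekman layers of rotating fluids: the case of general initial data, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{MR} N. Masmoudi, F. Rousset, Uniform regularity for the Navier--Stokes equation with Navier boundary condition, \emph{Arch. Ration. Mech. Anal.} 203 (2012).
\bibitem{MN} C. B. Morrey, L. Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, \emph{Comm. Pure Appl. Math.} 10 (1957).
\bibitem{MF} R. J. Munro, M. R. Foster, Spin-up in a semicircular cylinder, \emph{J. Fluid Mech.} 938 (2022), A15.
\bibitem{R} F. Rousset, Stability of large Ekman boundary layers in rotating fluids, \emph{Arch. Ration. Mech. Anal.} 172 (2004).
\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space I, II, \emph{Comm. Math. Phys.} 192 (1998).
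\bibitem{Se} J. Serrin, The initial value problem for the Navier--Stokes equations, in \emph{Nonlinear Problems}, University of Wisconsin Press, 1963.
\bibitem{St} K. Stewartson, On almost rigid rotations, \emph{J. Fluid Mech.} 3 (1957).
\bibitem{WS} J. D. A. Walker, K. Stewartson, The flow past a circular cylinder in a rotating frame, \emph{Z. Angew. Math. Phys.} 23 (1972).
\bibitem{WWZ} C. Wang, Y. Wang, Z. Zhang, Zero-viscosity limit of the Navier--Stokes equations in the analytic setting, \emph{Arch. Ration. Mech. Anal.} 224 (2017).
\end{thebibliography}

\end{document}
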